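# Optimal ε-regularity and finite-time singularities for the gradient flow of the Möbius energy

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

O'Hara's Möbius energy [O] of a closed embedded curve $\Gamma\subset\mathbb R^n$, localized to a set $A$, is
$$E_A(\Gamma)=\iint_{(\Gamma\cap A)^2}\Big(\frac1{|p-\tilde p|^2}-\frac1{d_\Gamma(p,\tilde p)^2}\Big)ds\,d\tilde s,\qquad E=E_{\mathbb R^n}.$$
Round circles have $E=4$, and we write $\mathcal E=E-4$. With $\kappa$ the curvature vector, the $L^2$-gradient is
$$H(p)=2\,\mathrm{p.v.}\!\int_\Gamma \mathsf h(p,\tilde p)\,d\tilde s,\qquad \mathsf h(p,\tilde p)=\Big(\frac{2(\tilde p-p)^\perp}{|\tilde p-p|^2}-\kappa(p)\Big)\frac1{|\tilde p-p|^2}.$$
A curve is *critical* if $H=0$. We study maximal smooth solutions $\Gamma_t$, $0\le t<T_{\max}$, of $\partial_t\gamma=-H$. Length is denoted by $L$.

**Previous results.** Short-time existence is due to He [He] and Blatt [B2]. The best regularity result I know of is Blatt's ε-regularity theorem [B4]. It gives a small $\varepsilon_0(n,E(\Gamma_0))>0$ such that, if $E_{B_r(z)}(\Gamma_0)\le\varepsilon_0$ for *all* $z$, then the flow exists for time $r^3$ with scale-invariant bounds on all derivatives. Blatt asks there for a local version. He also proves that planar curves converge to round circles.

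Global existence and convergence are known for flows of subcritical O'Hara and tangent-point energies [B3, DF]. Recent results on critical curves of $E$ are in [BGRM, MW]. To my knowledge it has remained open whether the Möbius flow can become singular at all.

**New results.** Define
$$\Theta_n=\inf\{\mathcal E(\Gamma):\ \Gamma\subset\mathbb R^n\text{ smooth, closed, critical, not a round circle}\}.$$
Then $\Theta_2=\infty$ by [He]. For $n\ge3$ we have $\Theta_n<\infty$, because prime knot types contain smooth minimizers [FHW, He]. We show below that $\Theta_n>0$.

**Theorem A (local ε-regularity with the optimal threshold).** *Let $\varepsilon<\Theta_n$ and $E_0<\infty$. There are $c>0$ and $C_k<\infty$, depending only on $n,E_0,\varepsilon$ (and $k$), such that every solution with $E(\Gamma_0)\le E_0$ has the following properties.*

1. *Suppose $L(\Gamma_t)\ge r$ and $E_{B_r(z)}(\Gamma_t)\le\varepsilon$ for one ball $B_r(z)$ and all $t\in[t_0-r^3,t_0]\subset[0,T_{\max})$. Then $|\partial_s^k\kappa|\le C_kr^{-k-1}$ on $\Gamma_{t_0}\cap B_{r/2}(z)$.*
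2. *Suppose $L(\Gamma_0)\ge r$ and $\sup_zE_{B_r(z)}(\Gamma_0)\le\varepsilon$. Then $T_{\max}>cr^3$, and $|\partial_s^k\kappa|\le C_kt^{-(k+1)/3}$ for $0<t\le cr^3$.*

*Both statements are false if $\varepsilon>\Theta_n$ and $E_0>4+\Theta_n$. Moreover, if $E(\Gamma_0)<4+\Theta_n$, the flow exists for all time and converges to a round circle.*

Part 2 contains Blatt's theorem: sufficiently small energy on all balls of radius $r$ implies its hypotheses at radius $c^{-1/3}r$. In the plane no smallness is needed.

The second result shows that singularities do occur. For a tame knot type $\mathfrak K$ in $\mathbb R^3$, let $\mathcal E(\mathfrak K)$ be the infimum of $\mathcal E$ over its smooth representatives.

**Theorem B (finite-time singularities).** *Let $\mathfrak K$ be nontrivial, and let $\Gamma_*\subset\mathbb R^3$ be a smooth planar Jordan curve that is not a round circle. There is $C<\infty$ such that for all small $\eta>0$ the set of smooth knots $\Gamma_0$ of type $\mathfrak K$ with*
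$$\operatorname{dist}_{\rm Hausdorff}(\Gamma_0,\Gamma_*)<\eta,\qquad \mathcal E(\Gamma_0)<\mathcal E(\Gamma_*)+\mathcal E(\mathfrak K)+\eta$$
*is nonempty, and every such knot has $T_{\max}\le C\eta$.*

Thus every nontrivial knot type contains a nonempty $C^\infty$-open set of initial curves that become singular in finite time. The main ingredient is a compactness theorem with no smallness assumption.

**Theorem C.** *Let $\Gamma_j\subset\mathbb R^n$ be smooth closed curves of length one with $E(\Gamma_j)\le E_0$ and $\|H_j\|_{L^2}\le K$. Suppose their arclength parametrizations converge uniformly to a curve that is not a round circle. Then they converge in $C^1$.*

The exception for circles is necessary (Lemma 2.2). I do not determine the value of $\Theta_n$ for $n\ge3$. In Theorem A(1) the energy hypothesis is imposed throughout the time interval.

**Borrowed ideas.** Section 3 uses standard point-picking. Section 4 uses Jones's β-numbers [J] and Simon's method of proving estimates by scaling [S]. Section 5 is a Pohozaev argument in the spirit of Topping's repulsion estimates for almost harmonic maps [T]. Kusner and Sullivan [KS] observed numerically that summands of composite knots pull tight.

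## 2. Preliminaries

Let $\gamma$ be an arclength parametrization and $T=\gamma'$. In double integrals, $\tilde s=s+w$ with $|w|\le L/2$. A tilde denotes evaluation at $\tilde s$, and $\Delta f=\tilde f-f$. The mean of $f$ between $s$ and $\tilde s$ is $\bar f$. Put
$$\omega=\bar T/|\bar T|,\qquad q=1-|\bar T|^2=\overline{|T-\bar T|^2},\qquad [f]^2=\iint|\Delta f|^2w^{-2}.$$
The energy integrand equals $q/(w^2(1-q))$. We quote three facts.

**(Q1)** [O, B1] If $E\le E_0$, then $|w|\le D_0|\Delta\gamma|$ with $D_0=D_0(E_0)$ (the *chord-arc bound*), and $[T]^2\le CE_0$.

Consequently, the length in any ball of radius $R$ is at most $CR$. Curves of length one with $E\le E_0$ subconverge, modulo translations, in $W^{1,2}$ to an embedded unit-speed curve with $[T]<\infty$. In particular, under an energy bound, Hausdorff convergence to a smooth Jordan curve implies $W^{1,2}$-convergence of suitable constant-speed parametrizations.

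**(Q2)** [FHW, BRS] For a closed curve of finite energy and $X\in H^{3/2}\cap W^{1,\infty}$,
$$\delta E(X)=\mathrm{p.v.}\!\iint\mathsf K_X,\qquad \mathsf K_X=\frac{T\cdot X'+\tilde T\cdot\tilde X'-2\Delta\gamma\cdot\Delta X/|\Delta\gamma|^2}{|\Delta\gamma|^2}.$$
For smooth curves this equals $\int H\cdot X\,ds$. If a finite-energy curve satisfies $\delta E(X)=0$ for all smooth $X$, then it is smooth.

**(Q3)** [He, B2] Smooth embedded initial curves have a unique short-time solution, and $\frac d{dt}E=-\|H\|_{L^2}^2$. A solution starting sufficiently close to a round circle in $C^\infty$ exists for all time and converges smoothly, after reparametrization, to a critical curve.

We also consider *complete* curves: smooth chord-arc curves parametrized by arclength on $\mathbb R$. For these $L=\infty$, and we set $\mathcal E=E$. Taking Fourier transforms gives
$$\mathrm{p.v.}\!\int_{\mathbb R}\frac{f(x+w)-f(x)-wf'(x)-\frac12w^2f''(x)}{w^4}\,dw=\frac\pi6|\partial|^3f(x).\tag{2.1}$$

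**The potential** (compare [O, FHW]). Define
$$V(s)=\lim_{\rho\to0}\Big(\int_{|w|>\rho}\frac{dw}{|\Delta\gamma|^2}-\frac2\rho\Big)=\int\Big(\frac1{|\Delta\gamma|^2}-\frac1{w^2}\Big)dw-\frac4L .$$
Then $\int V\,ds=\mathcal E$. Invert the arc $\{|w|\ge\rho\}$ in the unit sphere about $\gamma(s)$. The first integral is the length of the image, whose endpoints are at distance $2/\rho+O(\rho)$. Length minus chord increases when an arc is enlarged. Hence $V\ge0$, and $V>0$ everywhere unless the curve is a circle or a line.

In any regular parameter $u$, the quantity $|\gamma_u|V$ is the finite part of $\int|\gamma_u||\tilde\gamma_u||\Delta\gamma|^{-2}d\tilde u$. So if $\Phi$ maps $\Gamma$ diffeomorphically onto another curve, with stretch factor $J$, then
$$V_\Gamma-J\,V_{\Phi\Gamma}\circ\Phi=\int\Big(\frac1{|\Delta\gamma|^2}-\frac{J\tilde J}{|\Delta\Phi|^2}\Big)d\tilde s.\tag{2.2}$$
In particular $V\,ds$ is Möbius invariant. For a motion with velocity $X$ we get $\partial_t(V\,ds)=(\int\mathsf K_X\,d\tilde s)\,ds$.

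**Lemma 2.1.** *Let $\Gamma$ be smooth and closed with $E\le E_0$, and let $b(s,v)$ be smooth in $s$ and $v\in S^{n-1}$. Then*
$$\Big|\iint\frac{b(s,T)-b(s,\omega)+b(\tilde s,\tilde T)-b(\tilde s,\omega)}{|\Delta\gamma|^2}\Big|\le C(E_0)\|b\|,$$
*where $\|b\|^2=\sup_s\|b(s,\cdot)\|^2_{C^2}+\iint\|b(\tilde s,\cdot)-b(s,\cdot)\|_{C^1}^2w^{-2}$.*

*Proof.* Replacing $|\Delta\gamma|^2$ by $w^2$ costs at most $CE_0\|b\|$. Extend $b$ homogeneously of degree zero in $v$, and put $B(s)=\nabla_vb(s,T(s))$. Then $[B]\le C\|b\|$ and
$$b(s,T)-b(s,\omega)=B\cdot(T-\bar T)+O(\|b\|\,|T-\bar T|^2).$$
The error contributes at most $C\|b\|[T]^2$. For the main term, write $\bar T=\int_0^1T(s+\tau w)\,d\tau$, combine $w$ with $-w$, and use
$$\int B\cdot\big(2T-T(\cdot+\tau w)-T(\cdot-\tau w)\big)=\int\big(B(\cdot+\tau w)-B\big)\cdot\big(T(\cdot+\tau w)-T\big).$$
By Cauchy–Schwarz, the main term contributes at most $C[B][T]$. ∎

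**Lemma 2.2.** *Every smooth closed curve $\Gamma$ has orientation-preserving Möbius images $\Gamma_j$ converging to a given round circle in Hausdorff distance. If $\Gamma$ is not round, then $\max|\kappa_j|\to\infty$. Moreover,*
$$\lim_{r\to0}\limsup_j\sup_zE_{B_r(z)}(\Gamma_j)\le\mathcal E(\Gamma).$$

*Proof.* Send a point of $\Gamma$ to infinity. The image is asymptotic to a line. Dilate by $1/j$ and apply a fixed Möbius map taking the limiting line to the circle.

If curvatures were bounded along a subsequence, dominated convergence would give $E(\Gamma)=E(\Gamma_j)\to4$, so $\Gamma$ would be round. By Fatou's lemma, the pairs with $|\Delta\gamma|>2r$ carry, in the limit $j\to\infty$, energy at least $4-o(1)$ as $r\to0$. This gives the last assertion. ∎

## 3. Proof of Theorem A

Write $P_r(p,t)=B_r(p)\times[t-r^3,t]$. In this section flows consist of closed or complete curves with a fixed chord-arc bound, and they are $C^1$ in time with values in $C^\infty_{\rm loc}$.

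We use the following *point-picking* argument. Let $N\ge0$ be a continuous quantity on the flow that scales like inverse length, and suppose $N_0=N(0,0)$ is large. Put $A=N_0/4$. Starting at $(0,0)$, move from $(p,t)$ to a point of $P_{A/N(p,t)}(p,t)$ where $N$ is more than twice as large, for as long as this is possible. The process stays in $P_1(0,0)$ and terminates. After rescaling about the last point, $N(0,0)=1$ and $N\le2$ on $P_A(0,0)$.

**Lemma 3.1.** *If $p\in\Gamma_t$ and $|\kappa|\le1/r$ on $P_r(p,t)$, then $|\partial_s^k\kappa(p,t)|\le C(k,n,D_0)\,r^{-k-1}$.*

*Proof.* Take $r=1$, fix $k\ge4$, and let $N=\sum_{i=2}^k|\partial_s^i\gamma|^{1/(i-1)}$. Suppose $N(p,t)$ is unbounded over such flows. Point-picking gives flows with $N(0,0)=1$, and with $N\le2$ and $\kappa\to0$ on cylinders whose radii tend to infinity.

By interpolation, the time slices become straight in $C^{k-1,1/2}_{\rm loc}$. By the chord-arc bound, the tails of the integral defining $H$ are uniformly small. Hence $H\to0$ locally uniformly. Thus, for $-1\le t\le0$, the part of the curve in $\{|x|,|y|\le4\}\subset\mathbb R\times\mathbb R^{n-1}$ is, after a rotation, a single graph $y=u(x,t)$. Uniformly in $t$, the functions $u$ are bounded in $C^k$ and tend to zero in $C^{k-1}$.

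It suffices to bound $u(\cdot,0)$ in $C^{k,1/2}$ near $0$. Interpolation then gives $N(0,0)\to0$, a contradiction.

Let $\chi$ be an even cutoff supported in $[-1,1]$ and equal to one near zero. Define functions of $(x,w)$ by
$$P=\int_0^1u'(x+\tau w)\,d\tau,\qquad Q=2\int_0^1(1-\tau)u''(x+\tau w)\,d\tau,$$
$$A=\frac{\sqrt{1+|u'(x+w)|^2}}{(1+|P|^2)^2},\qquad B=A\Big(1-\frac{1+|P|^2}{1+|u'(x)|^2}\Big).$$
Apply the map $(v_x,v_y)\mapsto v_y-u'v_x$, which annihilates the tangent, to the flow equation. This gives
$$u_t=-2\,\mathrm{p.v.}\!\int\chi(w)\frac{A\,(Q-u''(x))+B\,u''(x)}{w^2}\,dw+R_0 .$$
The term $R_0$ comes from points at a definite distance from $(x,u(x))$. It is a smooth function of $(x,u,u',u'')$ with uniformly bounded derivatives, so it is bounded in $C^{k-2}$.

We have $B(x,0)=0$ and $A_0:=A(x,0)=(1+|u'|^2)^{-3/2}$. Therefore
$$\Psi=\big((A-A_0)(Q-u'')+Bu''\big)/w$$
is bounded in $C^{k-2}$. It follows that $\int\chi\,(\Psi(x,w)-\Psi(x,0))\,w^{-1}dw$ is bounded in $C^{k-3,1/2}$. Hence
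$$u_t+A_0\mathcal Qu=R,\qquad \mathcal Qu=2\,\mathrm{p.v.}\!\int\chi\,\frac{Q-u''}{w^2}\,dw,$$
with $R$ bounded in $C^{k-3,1/2}$.

By (2.1), $\mathcal Q$ differs from $\frac{2\pi}3|\partial|^3$ by an operator of order two. Its commutator with a cutoff also has order two. Let $v=\zeta u$, where $\zeta$ is a cutoff equal to one near $(0,0)$ and supported in $\{|x|<1,\ t>-1\}$. Since $A_0\to1$ in $C^{k-2}$,
$$\big\|v_t+\tfrac{2\pi}3|\partial|^3v\big\|_{C^{k-3,1/2}}\le o(1)\|v\|_{C^{k,1/2}}+C .$$
The standard linear estimate bounds $\sup_t\|v\|_{C^{k,1/2}}$ by a constant times the supremum of the left side. It follows from Duhamel's formula, since on frequencies of size $2^i$ the semigroup has $L^\infty$ operator norm at most $Ce^{-c8^it}$. Absorbing the $o(1)$ term finishes the proof. ∎

Lemma 3.1 and Arzelà–Ascoli give the following compactness statement. Suppose a sequence of flows has $0\in\Gamma_0$, $L(\Gamma_0)\to\infty$, and $|\kappa|\le2$ on $P_{R_j}(0,0)$ with $R_j\to\infty$. Then a subsequence converges locally smoothly to a flow of complete curves on $(-\infty,0]$ with every $\partial_s^k\kappa$ bounded. Both $H$ and $V$ converge locally uniformly, because the range $|w|>R$ contributes $O(1/R)$ to each.

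**Lemma 3.2.** *Suppose $|\kappa|\le\Lambda$ and $|\partial_s\kappa|\le\Lambda^2$ on the whole curve, and $\Lambda R\ge1$. Let $0\le\phi\le1$ be supported in a ball of radius $R$, with $|\nabla\phi|\le4/R$. Then along the flow*
$$\frac d{dt}\int\phi V\,ds\le C\Lambda^{5/4}R^{-1/4}\|H\|_{L^2}.$$

*Proof.* For normal $X$ we have $\mathsf K_X=X\cdot\mathsf h(p,\tilde p)+\tilde X\cdot\mathsf h(\tilde p,p)$. With $X=-H$, the derivative therefore equals
$$-\int\phi|H|^2-\int H\cdot\Big(V\nabla\phi+\int\Delta\phi\;\mathsf h\,d\tilde s\Big)ds .$$
Taylor's formula and the chord-arc bound give $V\le C\Lambda$ and $|\mathsf h|\le C\min(\Lambda^2/|w|,\Lambda/w^2)$. So the bracket is at most $C\Lambda R^{-1}(1+\log\Lambda R)$ everywhere. At distance $\varrho\ge2R$ from the centre of the ball it is at most $C\Lambda R\varrho^{-2}$. Its $L^2$-norm is thus at most $C\Lambda R^{-1/2}(1+\log\Lambda R)\le C\Lambda^{5/4}R^{-1/4}$. ∎

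**Lemma 3.3.** *A complete critical curve $M$ with $\mathcal E(M)<\Theta_n$ is a line.*

*Proof.* Invert $M$ at a point off $M$ and add the image of infinity. The result is a closed rectifiable Jordan curve $\Gamma$ with $\mathcal E(\Gamma)=\mathcal E(M)$. Let $s=0$ be the added point. By Möbius invariance, $\delta E(X)=0$ on $\Gamma$ whenever $X$ vanishes near $0$.

For smooth $X$, put $Y=X'$. Then
$$\mathsf K_X=\frac{T\cdot Y+\tilde T\cdot\tilde Y-2\bar T\cdot\bar Y}{w^2}+O\Big(\frac q{w^2}\big(|Y|+|\tilde Y|+|\bar Y|\big)\Big).$$
For fixed $w$, the first numerator has the same $s$-integral as $2\,\overline{(T-\bar T)\cdot(Y-\bar Y)}$. The first term therefore contributes at most $C[T][Y]$. By dominated convergence, $\delta E(X_i)\to0$ whenever $X_i'\to0$ in $H^{1/2}$, boundedly and almost everywhere.

Now let $X$ be any smooth field. By translation invariance we may assume $X(0)=0$. Choose logarithmic cutoffs $0\le\zeta_i\le1$, equal to one near $0$, with shrinking supports and $[\zeta_i]\to0$. Fix a bump $\psi$ of integral one supported away from $0$. Define $X_i$ by
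$$X_i(0)=0,\qquad X_i'=\zeta_iX'-\psi\int\zeta_iX'.$$
Then $X-X_i$ vanishes near $0$, so $\delta E(X)=\delta E(X_i)\to0$. By (Q2), $\Gamma$ is smooth and critical. Since $\mathcal E(\Gamma)<\Theta_n$, it is round, and $M$ is a line. ∎

**Proposition 3.4.** *Let $\varepsilon<\Theta_n$. Suppose a flow of closed curves satisfies $E\le E_0$, $L\ge r$ and $\int_{\Gamma_t\cap B_r(p)}V\,ds\le\varepsilon$ for $t\in[t_0-r^3,t_0]$, where $p\in\Gamma_{t_0}$. Then $|\partial_s^k\kappa(p,t_0)|\le C_kr^{-k-1}$.*

*Proof.* It suffices to treat $k=0$: one then applies that case on smaller cylinders and uses Lemma 3.1. Suppose the case $k=0$ fails. Point-picking and compactness give a flow of complete curves $M_t$, $t\le0$, with all derivatives of curvature bounded and
$$|\kappa(0,0)|=1,\qquad \mathcal E(M_t)\le\varepsilon,\qquad\int_{-\infty}^0\|H\|_{L^2}^2\,dt\le E_0 .$$

No $M_t$ is a line. Otherwise, integrating Lemma 3.2 from $t$ to $0$ and letting $R\to\infty$ would give $\mathcal E(M_0)=0$.

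We may therefore choose points $(p_i,t_i)$ with $t_i\le-i$ and
$$|\kappa(p_i,t_i)|\ge\tfrac12\sup_{t\le-i}\sup_{M_t}|\kappa|>0.$$
Rescale about these points to unit curvature and pass to a limit again. The dissipation integral is scale invariant, and its part over $(-\infty,t_i]$ tends to zero. The limit is thus a complete critical curve with $\mathcal E\le\varepsilon$ that is not a line. This contradicts Lemma 3.3. ∎

**Proof of Theorem A.** Fix $\varepsilon<\varepsilon_1<\varepsilon_2<\Theta_n$. For $p\in B_{r/2}(z)$ and $\vartheta\le1/4$, the linear growth of length gives
$$\int_{\Gamma\cap B_{\vartheta r}(p)}V\,ds\le E_{B_r(z)}(\Gamma)+C\vartheta.$$
Choose $\vartheta$ with $C\vartheta\le\varepsilon_1-\varepsilon$. Part 1 now follows from Proposition 3.4.

*Part 2.* With $\rho=\vartheta r$ we have
$$L(\Gamma_0)\ge\rho,\qquad\sup_z\int_{\Gamma_0\cap B_\rho(z)}V\,ds\le\varepsilon_1.\tag{3.1}$$
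Scale so that $\rho=1$. Let $\phi_z$ be the translates of a cutoff with $1_{B_{1/2}}\le\phi\le1_{B_1}$. Let $t_1\le\min(T_{\max},1/8)$ be maximal such that $L\ge1/2$ and $\sup_z\int\phi_zV\le\varepsilon_2$ on $[0,t_1)$.

On this interval, Proposition 3.4 with radius $t^{1/3}$ gives $|\partial_s^k\kappa|\le C_kt^{-(k+1)/3}$. Use Lemma 3.2, the bound $|\frac d{dt}L|\le\max|\kappa|\,L^{1/2}\|H\|_{L^2}$, and $\int\|H\|_{L^2}^2dt\le E_0$. They yield
$$\int_{\Gamma_t}\phi_zV\le\varepsilon_1+Ct^{1/12},\qquad|L(\Gamma_t)^{1/2}-L(\Gamma_0)^{1/2}|\le Ct^{1/6}.$$
Hence $t_1\ge\min(T_{\max},2c)$ for some $c>0$. If $T_{\max}\le c$, the estimates and the chord-arc bound give a smooth embedded limit at $T_{\max}$. Then (Q3) contradicts maximality. This proves part 2.

*Convergence.* If $\mathcal E(\Gamma_0)<\Theta_n$, then (3.1) holds at every time, with $\rho=L(\Gamma_t)$ and $\varepsilon_1=\mathcal E(\Gamma_0)$. Put $t_0=0$ and $t_{i+1}=t_i+cL(\Gamma_{t_i})^3<T_{\max}$. Rescale the flow on $[t_i,t_{i+1}]$ to unit initial length. On the second half of the interval it has uniform smooth bounds, and its dissipation tends to zero as $i\to\infty$. So suitable rescaled slices converge smoothly to a closed critical curve with $\mathcal E<\Theta_n$, which is a round circle. By (Q3) the flow is global and converges to a critical curve, which is again round.

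*Sharpness.* Let $\varepsilon>\Theta_n$ and $E_0>4+\Theta_n$. Choose a non-round critical curve with $\mathcal E<\min(\varepsilon,E_0-4)$. Its images from Lemma 2.2 are stationary solutions with unbounded curvature. For a fixed small $r$ and large $j$ they satisfy the hypotheses of both parts.

*Positivity of $\Theta_n$.* If $\Theta_n=0$, Lemma 2.2 gives critical curves with $\mathcal E\to0$, $\max|\kappa|=1$ and $L\to\infty$. Centred at a point of maximal curvature, they subconverge by Lemma 3.1 to a non-straight complete curve with $\mathcal E=0$. This is impossible. ∎

## 4. Decay of flatness

Throughout Sections 4 and 5, $E\le E_0$. Fix $a=9/10$ and $\alpha=7/5$. For $I(s,r)=[s-r,s+r]$ with $r\le L/2$, define
$$\beta(s,r)^2=\min_{\text{lines }\ell}\ r^{-3}\int_{I(s,r)}\operatorname{dist}(\gamma,\ell)^2 .$$
For every unit vector $v$, Poincaré's inequality gives the first estimate below. Averaging over $v=T(\tilde s)$ gives the second:
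$$\beta(s,r)^2\le \frac Cr\int_{I(s,r)}|T-v|^2,\qquad\beta(s,r)^2\le C\iint_{I(s,r)^2}\frac{|\Delta T|^2}{w^2}.\tag{4.1}$$

A sequence of smooth closed curves with $L_j\to\infty$ is *flat*, with amplitudes $\epsilon=\epsilon_j\to0$ and finite singular set $Z\subset\mathbb R$, if the following hold for large $j$:

- $\beta(0,R)\le C\epsilon R^a$ for $1\le R\le L_j/2$;
- $\beta(s,r)\le C\epsilon r^{-\alpha}$ for $r\le1$, locally uniformly in $s\in\mathbb R$;
- $\beta(s,r)\le C\epsilon r^{a}$ for $r\le1$, locally uniformly in $s\in\mathbb R\setminus Z$.

We usually omit the index $j$.

**Lemma 4.1.** *After rigid motions and passage to a subsequence, a flat sequence $\gamma=(x,y)\in\mathbb R\times\mathbb R^{n-1}$ converges locally uniformly to $s\mapsto s\mathbf e$, where $\mathbf e=(1,0)$. Moreover:*

1. *$\int_{-R}^R|y|^2\le C\epsilon^2R^{3+2a}$ for $1\le R\le L/2$;*
2. *$|y|+|T-\mathbf e|\le C\epsilon$ locally uniformly off $Z$;*
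3. *$y/\epsilon$ converges to a function $u$ in $L^2_{\rm loc}(\mathbb R)$, and locally uniformly off $Z$.*

*Proof.* Consider an interval $I(s,r)$ and an interval of comparable length containing it. Let $\ell,\ell'$ be their optimal lines, and let $b$ be the sum of their β-numbers. By Chebyshev's inequality and the chord-arc bound, there are two points of the smaller arc, at mutual distance at least $cr$, that lie within $Cbr$ of both lines. Hence the lines make an angle at most $Cb$, and
$$|\operatorname{dist}(p,\ell)-\operatorname{dist}(p,\ell')|\le Cb\,(r+|p-\gamma(s)|).$$

Take the optimal line for $I(0,1)$ as the $x$-axis, with $x(0)=0$. Summing this comparison over increasing dyadic scales gives (1). By (Q1), the limit is an injective unit-speed curve in the axis, and $T$ converges in $L^2_{\rm loc}$. So we may assume the limit is $s\mathbf e$.

Summing over decreasing dyadic scales gives $|y|+|y'|\le C\epsilon$ off $Z$. Since $T$ is continuous and tends to $\mathbf e$ in $L^2_{\rm loc}$, this gives (2). At $z\in Z$ the same summation, stopped at scale $r$, gives
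$$\int_{I(z,r)}|y|^2\le C\epsilon^2r^{3-2\alpha}.$$
Since $\alpha<3/2$, this bound, (2) and Arzelà–Ascoli imply (3). ∎

### Test fields

Let $F=(g,f)\in C_c^\infty(\mathbb R;\mathbb R\times\mathbb R^{n-1})$ be supported in $[-R_1,R_1]$, with $R_1\ge2$. Assume $F$ is a polynomial of degree at most two near each point of $Z$. Define
$$X(x,y)=\Big(g-f'\!\cdot y-\tfrac12g''|y|^2,\ \ f+g'y+\tfrac12|y|^2f''-(f''\!\cdot y)\,y\Big),$$
with $g$ and $f$ evaluated at $x$.

If $F$ is quadratic, then $X$ is an infinitesimal Möbius transformation. In general, differentiation gives, for unit vectors $v$,
$$v\cdot DX\,v=\sigma+b(x,y,v),\qquad\sigma=g'-f''\!\cdot y,$$
where $b$ is linear in $F'''(x)$ and quadratic in $y$.

Fix $R\ge10D_0R_1$. Call the arc $|s|\le R$ *near* and the rest of the curve *far*. We vary the curve by $X\circ\gamma$ on the near arc and by zero on the far arc. For large $j$ this is a smooth variation. Put
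$$U(p)=\int_{\rm far}\frac{d\tilde s}{|p-\tilde p|^2},\qquad \mathsf k_0(x,\tilde x)=\frac{g'(x)+g'(\tilde x)-2\Delta g/\Delta x}{(\Delta x)^2},$$
$$\mathsf k_1=y\cdot c(x,\tilde x)+\tilde y\cdot c(\tilde x,x),\qquad c(x,\tilde x)=2\,\frac{\Delta f-f'(x)\Delta x-\frac12f''(x)(\Delta x)^2}{(\Delta x)^4}.$$

**Lemma 4.2.** *For fixed $F$ and $R$,*
$$\delta E(X)=\iint_{\rm near^2}(\mathsf k_0+\mathsf k_1)+2\int_{\rm near}(\sigma U+X\cdot\nabla U)\,ds+O(\epsilon^2).\tag{4.2}$$
*On $\{|x|\le R_1,\ |y|\le1\}$, the function $U$ and its derivatives are $O(1/R)$. The functions $\nabla_yU(x,0)$ and $\partial_x\nabla_yU(x,0)$ are $O(\epsilon/R)$. These bounds on $U$ are uniform in $R$.*

*Proof.* The bounds on $U$ follow from $|p-\tilde p|\ge|\tilde s|/(2D_0)$ and from
$$\int_{\rm far}|\tilde y|\,|\tilde s|^{-4}\,d\tilde s\le C\epsilon R^{a-2},$$
which is a consequence of Lemma 4.1(1).

Along the curve, $b$ is supported in a fixed compact set disjoint from $Z$. There $b$ and $\partial_sb$ are $O(\epsilon^2)$, together with their $v$-derivatives. By Lemma 2.1, at cost $O(\epsilon^2)$ we may replace $\mathsf K_X$ by
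$$\mathsf k=\frac{\omega\cdot DX(p)\omega+\omega\cdot DX(\tilde p)\omega-2\Delta\gamma\cdot\Delta X/|\Delta\gamma|^2}{|\Delta\gamma|^2}.$$
Here $X$ and $DX$ are read as zero at far points. Far–far pairs contribute nothing. Near–far pairs give the second term of (4.2), up to $O(\epsilon^2)$.

For near–near pairs, the error formula for the trapezoidal rule gives
$$\mathsf k=\int_0^1\tau(1-\tau)\,\omega\cdot D^3X(p+\tau\Delta\gamma)[\omega,\omega,\omega]\,d\tau .$$
So $\mathsf k$ is a smooth function of $(x,\tilde x,y,\tilde y,\Delta y/\Delta x)$. Direct expansion shows that its terms of order zero and one in the last three variables are $\mathsf k_0$ and $\mathsf k_1$.

If $s$ and $\tilde s$ lie in a small fixed neighbourhood of the same point of $Z$, then $X$ is Möbius there, and $\mathsf k=\mathsf k_0=\mathsf k_1=0$. For all other pairs, either $|s-\tilde s|\ge c$, or the interval between them stays away from $Z$. In both cases $|\Delta y/\Delta x|\le C(\epsilon+|y|+|\tilde y|)$. Hence
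$$|\mathsf k_1|\le C(\epsilon+|y|+|\tilde y|),\qquad|\mathsf k-\mathsf k_0-\mathsf k_1|\le C(\epsilon^2+|y|^2+|\tilde y|^2).\tag{4.3}$$
Integrating the second bound proves (4.2). ∎

**Lemma 4.3.** *If a flat sequence has $\|H\|_{L^2}=o(\epsilon)$, then $\beta(0,1)=o(\epsilon)$.*

*Proof.* It suffices to prove this along a subsequence as in Lemma 4.1. Take $g=0$ in (4.2), so that $\mathsf k_0=0$. The left side is $o(\epsilon)$, and the $U$-term is $O(\epsilon/R)$. Divide by $\epsilon$ and let $j\to\infty$, using (4.3) and Lemma 4.1(3). Then let $R\to\infty$. By (2.1),
$$\int u\cdot|\partial|^3f=0\tag{4.4}$$
for all $f\in C_c^\infty$ that are quadratic near $Z$.

Any $f\in C^\infty_c$ is an $H^3$-limit of such functions with uniformly bounded supports. To see this, cut off $f'''$ near $Z$ and restore its three vanishing moments with bumps away from $Z$. Since $u\in L^2_{\rm loc}$ and $\int|u|(1+|x|)^{-4}<\infty$, identity (4.4) extends to all $f\in C_c^\infty$, and then to Schwartz functions.

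Thus $\hat u$ is supported at the origin, and $u$ is a polynomial. By Lemma 4.1(1) and $a<1$, it is affine. Comparing the curve with the line $y=\epsilon u(x)$ and using Lemma 4.1(3) gives the claim. ∎

**Proposition 4.4.** *Given $n,E_0,K,N$, there are $\delta=\delta(N)>0$ and $C<\infty$ with the following property. Let $\Gamma$ be smooth of length one, with $\|H\|_{L^2}\le K$. Let $0<r_0\le1/2$ and $0<\lambda\le1$. Let $S$ be a union of at most $N$ closed parameter intervals of length at most $\lambda$. Suppose*
$$\beta(s,r)\le\delta\quad\text{whenever } r\le r_0\text{ and }(s\notin S\text{ or }r>\lambda).$$
*Then, with $d=\operatorname{dist}(s,S)\in[0,\infty]$, for all $s$ and all $r\le1/2$,*
$$\beta(s,r)\le C\,G(s,r),\qquad G(s,r)=\Big(\frac r{r_0}\Big)^a+\Big(\frac r{r+d}\Big)^a\Big(\frac\lambda{\lambda+r+d}\Big)^\alpha .$$

*Proof.* We first record two properties of $G$. Rescale all lengths so that a given pair $(s,r)$ becomes $(0,1)$. Directly from the definition, for $R\ge1$, $|s|\le R$ and $r\le1$,
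$$G(0,R)\le R^aG(0,1),\qquad G(s,r)\le C_R\,G(0,1)\,r^a\big(1+(r+d(s))^{-a-\alpha}\big).\tag{4.5}$$

Suppose the proposition fails. Then there are examples with $\delta_j\to0$ and $M_j=\sup\beta/G\to\infty$. Each $M_j$ is finite by smoothness. Choose $(s_j,r_j)$ at which the ratio is at least $M_j/2$.

Since β-numbers are bounded, $G(s_j,r_j)\to0$. So $r_j/r_0\to0$ and, along a subsequence, either $d(s_j)/r_j\to\infty$ or $\lambda/r_j\to0$. In both cases
$$\epsilon_j:=\beta(s_j,r_j)\le\delta_j\to0.$$

Rescale $(s_j,r_j)$ to $(0,1)$. Along a further subsequence, each interval of $S$ shrinks to a point or leaves every compact set. By (4.5) and the choice of $(s_j,r_j)$, the rescaled sequence is flat with amplitudes $\epsilon_j$. Its gradients satisfy
$$\|H\|_{L^2}\le Kr_j^{3/2}\le K\,G(s_j,r_j)\le2K\epsilon_j/M_j.$$
This contradicts Lemma 4.3. ∎

## 5. Proof of Theorem C

It suffices to find a subsequence converging in $C^1$. Let $\gamma_\infty$ be the limit curve.

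**Step 1: the concentration scale.** Let $\delta_1=\delta(1)$. By (4.1), the number of disjoint intervals with $\beta>\delta_1$ is bounded by some $N$ independent of $j$. Put $\delta_2=\min(\delta_1,\delta(N))$. Since $[T_\infty]<\infty$, (4.1) gives $r_0$ such that $\beta_\infty(s,r)\le\delta_2/2$ for all $s$ and all $r\le r_0$.

Call $(s,r)$ *bad* for $\Gamma_j$ if $r\le r_0$ and $\beta(s,r)\ge\delta_2$. Suppose infinitely many $\Gamma_j$ have no bad pair. Proposition 4.4 with $S=\emptyset$ gives $\beta\le Cr^a$ for them. The comparison of lines in the proof of Lemma 4.1 then bounds $T_j$ in $C^{0,a}$, and we are done.

Otherwise, let $(s_j,\lambda_j)$ be a bad pair of maximal radius. We derive a contradiction. By uniform convergence, $\lambda=\lambda_j\to0$. We may assume $s_j\to s_\infty$.

We claim that for some constant $A$ and all large $j$, every bad $(s,r)$ has $s$ within $A\lambda$ of a point $s'$ with $\beta(s',r')>\delta_1$ for some $r'\le r_0$. If not, apply Proposition 4.4 with the single interval complementary to $(s-A\lambda,s+A\lambda)$, and with length parameter $1$. It gives
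$$\beta(s,r)\le C\big((\lambda/r_0)^a+A^{-a}\big),$$
which is less than $\delta_2$ for large $A$ and $j$. This proves the claim.

Necessarily $r'\le\lambda$. So a maximal $3\lambda$-separated family of such points $s'$ has at most $N$ members. All centres of bad pairs therefore lie in a union $S$ of at most $N$ intervals of length $C\lambda$. Proposition 4.4 applies to this $S$, with length parameter $C\lambda$.

**Step 2: an intermediate scale.** Pass to a subsequence such that, for each interval of $S$, the logarithm to base $\lambda$ of its distance from $s_j$ converges in $[0,\infty]$. Choose $\mu\in[0.58,0.62]$ different from these finitely many limits, and set $\rho=\lambda^\mu$.

Rescale $(s_j,\rho)$ to $(0,1)$. By Proposition 4.4 and (4.5), we obtain a flat sequence with $Z=\{0\}$ and amplitudes $\epsilon\le C(\rho^a+(\lambda/\rho)^\alpha)$. The numbers $\mu$, $a\mu$ and $\alpha(1-\mu)$ all exceed $1/2$, so
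$$\epsilon^2+\rho^2=o(\lambda).\tag{5.1}$$

Work in the coordinates of Lemma 4.1. Put
$$d\nu=ds-dx=\tfrac12|T-\mathbf e|^2ds,\qquad m=\nu([-\tfrac12,\tfrac12]).$$
The bad pair $(s_j,\lambda)$ and (4.1) give
$$\rho m\ge c\lambda.\tag{5.2}$$

**Step 3: a localized dilation.** In Lemma 4.2 take $f=0$, $R=20D_0$, and $g$ supported in $[-2,2]$ with $g(x)=x$ on $[-1,1]$. Then $\mathsf k_1=0$. By Lemma 4.1(2), the near arc outside $[-\frac12,\frac12]$ has $\nu$-measure $O(\epsilon^2)$. Let
$$x_\pm=x(\pm R),\qquad U_0(x)=U(x,0),\qquad U_\ell(x)=\frac1{x_+-x}+\frac1{x-x_-}.$$

The bounds on $U$ give $\sigma U+X\cdot\nabla U=(gU_0)'(x)+O(|y|^2+\epsilon|y|)$. The $dx$-integral of $(gU_0)'$ vanishes. So the second term of (4.2) is
$$2\int(gU_0)'\,d\nu+O(\epsilon^2).$$

For the first term, note that $\mathsf k_0=\partial_{\tilde x}\big((\Delta g-g'(x)\Delta x)/(\Delta x)^2\big)$. Hence
$$\int_{x_-}^{x_+}\mathsf k_0\,d\tilde x=-(gU_\ell)'(x).$$
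Also $\iint\mathsf k_0\,d\nu\,d\tilde\nu=O(\epsilon^2)$, because $\mathsf k_0=0$ on $[-1,1]^2$. Substituting $ds=dx+d\nu$ in both variables, we obtain
$$\delta E(X)=2\int_{-1/2}^{1/2}\Xi(x(s))\,d\nu+O(\epsilon^2),\qquad\Xi(x)=\big(x\,(U_0-U_\ell)\big)'.\tag{5.3}$$

**Step 4: positivity of $\Xi$.** For $|x|\le1$, let $\zeta=(\tilde p-x\mathbf e)/|\tilde p-x\mathbf e|^2$ parametrize the inverted far arc. Orient it from the image of $\gamma(-R)$ to the image of $\gamma(R)$. Then $|\zeta|\le1/10$, and differentiation gives
$$(xU_0)'=\int(1+2x\zeta_1)\,|d\zeta| .$$
At the endpoints, $\zeta_1=1/(x_\pm-x)+O(\epsilon^2)$. Therefore
$$(xU_\ell)'=\int(1+2x\zeta_1)\,d\zeta_1+O(\epsilon^2).$$
Subtracting,
$$\Xi(x)\ge\tfrac12\int(|d\zeta|-d\zeta_1)-C\epsilon^2.$$
The last integral is at least the length minus the chord of any subarc of $\zeta$.

Since $\gamma_\infty$ is not round, it has a compact subarc avoiding $\gamma_\infty(s_\infty)$ whose inversion at that point is not a straight segment. For large $j$, the corresponding subarc of $\Gamma_j$ lies in the far arc. In the original units, length minus chord of its inversion converges to a positive number, uniformly in $|x|\le1$. Our rescaling multiplies inverted lengths by $\rho$.

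Hence $\Xi\ge c\rho-C\epsilon^2\ge c\rho/2$ on $[-1,1]$. By (5.3),
$$\delta E(X)\ge c\rho m-C\epsilon^2.$$

**Step 5: the contradiction.** We have $X=g\mathbf e+O(|y|)$, so $\|X^\perp\|_{L^2}\le C(m^{1/2}+\epsilon)$. The rescaled gradient is normal and has $L^2$-norm at most $K\rho^{3/2}$. Thus
$$c\rho m\le C\epsilon^2+C\rho^{3/2}(m^{1/2}+\epsilon).$$
Young's inequality gives $\rho m\le C(\epsilon^2+\rho^2)$. This contradicts (5.1) and (5.2). ∎

## 6. Proof of Theorem B

Scale $\Gamma_*\subset\mathbb C\times\{0\}$ to length one, with arclength parametrization $\gamma_*$. In a thin tube around $\Gamma_*$, let $\theta(p)$ be the parameter of the nearest point. For a smooth closed curve $\Gamma$ in the tube, put
$$u=\gamma-\gamma_*(\theta),\qquad\tau=\gamma_*'(\theta),\qquad h=\max|u|,\qquad m=\int|T-\tau|^2ds .$$

Assume $E(\Gamma)\le E_0$, and let the Hausdorff distance from $\Gamma$ to $\Gamma_*$ tend to zero. By (Q1), for a suitable orientation $\theta|_\Gamma$ has degree one, $L\to1$ and $m\to0$. In particular, the Hausdorff distance then equals $h$. We also have
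$$\theta'=1-\tfrac12|T-\tau|^2+O(|u|),\qquad\|u'\|_{L^2}\le C(h+m^{1/2}),\qquad h^2\le\int|u|\,ds.\tag{6.1}$$
The last inequality holds because $|u|$ is 1-Lipschitz.

### Straightening the tube

Choose a smooth isotopy of parametrized plane curves from $\gamma_*$ to a round circle $\gamma_\circ$. Let $M_\theta$ be the fractional linear map with
$$M_\theta(\gamma_*(\tilde\theta))=\gamma_\circ(\tilde\theta)+O(|\tilde\theta-\theta|^3).$$
Extend it to an orientation-preserving Möbius map of space, and define $\Phi(p)=M_{\theta(p)}(p)$.

Differentiate the defining relation in $\theta$. It shows that the infinitesimal Möbius transformation $(DM_\theta)^{-1}\partial_\theta M_\theta$ has a double zero at $\gamma_*(\theta)$. So $\partial_\theta M_\theta(p)=O(|p-\gamma_*(\theta)|^2)$. For unit vectors $v$ it follows that
$$\log|D\Phi(p)v|=\log\sigma(p)+b(p,v),$$
where $\sigma>0$ is smooth, and $b$ is smooth and vanishes to second order along $\Gamma_*$.

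The map $\Phi$ embeds a thin tube. The same construction along the isotopy joins $\Phi$ to the identity through embeddings of that tube. Hence $\Phi$ preserves knot types.

**Proposition 6.1.** *There are $c,C_1>0$ such that every smooth $\Gamma$ with $E(\Gamma)\le E_0$ that is sufficiently Hausdorff close to $\Gamma_*$ satisfies*
$$cm-C_1\!\int|u|\ \le\ \mathcal E(\Gamma)-\mathcal E(\Phi\Gamma)-\mathcal E(\Gamma_*)\ \le\ C_1m+C_1\!\int|u| .$$

*Proof.* Call an error *admissible* if it is $O(\int|u|+hm^{1/2})+o(m)$. By (6.1), $h^2$ is admissible, and so is $[u]^2\le C\|u\|_{L^2}\|u'\|_{L^2}$. Let $V_*$ be the potential of $\Gamma_*$. We show that, up to admissible errors,
$$\mathcal E(\Gamma)-\mathcal E(\Phi\Gamma)=\mathcal E(\Gamma_*)+\int V_*(\theta)\,|T-\tau|^2ds.\tag{6.2}$$
Since $\min V_*>0$, Young's inequality then proves the proposition.

*Removing the tangents.* Put
$$\psi=\log\frac{|D\Phi(p)\omega|\,|D\Phi(\tilde p)\omega|\,|\Delta\gamma|^2}{|\Delta\Phi|^2},\qquad A=b(p,T)-b(p,\omega)+b(\tilde p,\tilde T)-b(\tilde p,\omega).$$
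By (2.2), the left side of (6.2) is $\iint(1-e^{\psi+A})|\Delta\gamma|^{-2}$.

Near the diagonal, $|\Delta\Phi|/|\Delta\gamma|=|\int_0^1D\Phi(p+t\Delta\gamma)\,\omega\,dt|$. This exhibits $\psi$ as a smooth function of independent variables $(p,\tilde p,\omega)$. It is symmetric in $p,\tilde p$ and zero for $p=\tilde p$, so it vanishes there to second order. Since $\Delta\gamma=\pm|\Delta\gamma|\,\omega$, we can write
$$(1-e^\psi)|\Delta\gamma|^{-2}=\mathsf k(p,\tilde p,\omega),$$
where $\mathsf k$ is smooth, even in $\omega$, and independent of $\Gamma$. The integrand is therefore
$$\mathsf k-A|\Delta\gamma|^{-2}+O\big(|A|+A^2w^{-2}\big).$$
Since $|A|\le Ch^2(|T-\omega|+|\tilde T-\omega|)$, the last term integrates to $O(h^2)$. Along $\Gamma$ we have $\|\partial_sb\|_{C^1}\le C(h^2+h|T-\tau|)$. Lemma 2.1 thus bounds the integral of the middle term by $C(h^2+hm^{1/2})$.

*Projecting to $\Gamma_*$.* Let $\omega_*$ be the direction of the chord of $\Gamma_*$ between $\theta$ and $\tilde\theta$. Near the diagonal, orient it so that it extends $\gamma_*'$ smoothly. Put
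$$\mathsf k_*(\theta,\tilde\theta)=\mathsf k(\gamma_*(\theta),\gamma_*(\tilde\theta),\omega_*).$$
The sine of the angle between $\omega$ and $\omega_*$ is at most $|\Delta u|/|\Delta\gamma|$. For $|w|\ge1/10$ this gives $\mathsf k=\mathsf k_*+O(|u|+|\tilde u|)$. For $|w|\le1/10$, Taylor expansion on projective space gives
$$\mathsf k=\mathsf k_*+(\xi\cdot\omega)(\omega_*\cdot\omega)+O\big(|u|+|\tilde u|+|\Delta u|^2w^{-2}\big),$$
with a smooth vector $\xi(\theta,\tilde\theta)\perp\omega_*$. The integral of this remainder is admissible. Next,
$$(\xi\cdot\omega)(\omega_*\cdot\omega)=\frac{\xi\cdot\Delta u}w\,\frac{\omega_*\cdot\bar T}{|\bar T|^2}=\frac{\xi\cdot\Delta u}w\Big(1+O\big(w^2+\overline{|T-\tau|^2}\big)\Big).$$
Since $|\Delta u|\le C\min(|w|,h)$, the error here integrates to $O(\int|u|+mh\log(1/h))$, which is admissible.

Finally, $\xi$ is uniformly Lipschitz in $(s,\tilde s)$. So the principal value integral of $\xi/w$ in either variable is bounded, and $\iint\xi\cdot\Delta u/w=O(\int|u|)$.

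*The main term.* It remains to evaluate $\iint\mathsf k_*\,ds\,d\tilde s$. Since $\Phi\Gamma_*$ is round, (2.2) gives $\int\mathsf k_*\,d\tilde\theta=V_*(\theta)$. Substitute $ds=d\theta+(1-\theta')\,ds$ in both variables. Using (6.1) and the fact that $\theta$ has degree one,
$$\iint\mathsf k_*\,ds\,d\tilde s=\mathcal E(\Gamma_*)+\int V_*\,|T-\tau|^2ds+O\Big(\int|u|+m^2\Big).$$
This proves (6.2). ∎

### Conclusion

Fix $E_0=5+\mathcal E(\Gamma_*)+\mathcal E(\mathfrak K)$.

*The set of initial curves is nonempty.* Take a smooth knot of type $\mathfrak K$ with $\mathcal E<\mathcal E(\mathfrak K)+\eta/2$. By Lemma 2.2 it has Möbius images $\Lambda_j$ converging to the circle $\Phi\Gamma_*$. The knots $\Gamma_j=\Phi^{-1}\Lambda_j$ have type $\mathfrak K$ and converge to $\Gamma_*$.

A fixed smooth diffeomorphism preserves uniform bounds on the chord-arc constant and on $[T]$. Since $E\le CD_0^2[T]^2$, the energies of $\Gamma_j$ are bounded. The upper estimate in Proposition 6.1, applied with this energy bound, gives
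$$\limsup_j\mathcal E(\Gamma_j)\le\mathcal E(\Gamma_*)+\mathcal E(\mathfrak K)+\eta/2.$$

*A Lyapunov function.* Let $\mathcal U$ be the set of smooth knots of type $\mathfrak K$ with $E\le E_0$ and Hausdorff distance at most $\eta_0$ from $\Gamma_*$. Here $\eta_0$ is small and will be fixed below. Define $\mathcal A(\Gamma)=\int_\Gamma|u|\,d\theta$. By (6.1), $\int|u|\,ds\le2\mathcal A+hm$ on $\mathcal U$.

Since $\Phi\Gamma$ has type $\mathfrak K$, we have $\mathcal E(\Phi\Gamma)\ge\mathcal E(\mathfrak K)$. Proposition 6.1 therefore gives, for small $\eta_0$,
$$\mathcal L(\Gamma):=\mathcal E(\Gamma)-\mathcal E(\Gamma_*)-\mathcal E(\mathfrak K)+2(C_1+1)\mathcal A(\Gamma)\ \ge\ \int|u|\,ds\ \ge\ h^2\quad\text{on }\mathcal U.\tag{6.3}$$

The functional $\mathcal A$ is the integral of the fixed 1-form $\operatorname{dist}(\cdot,\Gamma_*)\,d\theta$. This form is the uniform limit, as $\iota\downarrow0$, of the smooth forms $(\operatorname{dist}^2+\iota)^{1/2}d\theta$, whose exterior derivatives are uniformly bounded. By Stokes' theorem, $|\frac d{dt}\mathcal A|\le C\int|H|\,ds$ for almost every $t$. So while the flow is in $\mathcal U$,
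$$\frac d{dt}\mathcal L\le-\|H\|_{L^2}^2+C\|H\|_{L^2}.$$

By Theorem C, $\inf_{\mathcal U}\|H\|_{L^2}\to\infty$ as $\eta_0\to0$. Otherwise a sequence of nontrivial knots would converge in $C^1$ to the unknot $\Gamma_*$, which is impossible. Fix $\eta_0$ so small that $\frac d{dt}\mathcal L\le-1$ while the flow is in $\mathcal U$.

*Finite lifespan.* Let $\Gamma_0$ be as in Theorem B. Then $\mathcal L(\Gamma_0)\le C\eta$. Take $\eta<\min(1,\eta_0)$ so small that $C\eta<\eta_0^2$. The flow preserves the knot type and does not increase the energy, so it can leave $\mathcal U$ only by reaching $h=\eta_0$. But as long as it stays in $\mathcal U$, (6.3) gives
$$0\le h(\Gamma_t)^2\le\mathcal L(\Gamma_t)\le C\eta-t<\eta_0^2 .$$
The flow therefore remains in $\mathcal U$ on all of $[0,T_{\max})$, and the same inequality forces $T_{\max}\le C\eta$. ∎
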